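\documentclass[12pt]{article}
\usepackage{fullpage,amsfonts,amsmath,amsthm}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{observation}[lemma]{Observation}

\newcommand{\D}{\Delta}
\newcommand{\la}{\lambda}
\newcommand{\g}{\gamma}
\newcommand{\ex}{\mathbf{E}}
\newcommand{\pr}{\mathbf{Pr}}
\newcommand{\cc}{\mathcal{C}}
\newcommand{\ce}{\mathcal{E}}
\newcommand{\tH}{\widetilde H}
\newcommand{\proofstart}{\noindent{\bf Proof\hspace{2em}}}
\newcommand{\proofend}{\hspace*{\fill}\mbox{$\Box$}\vspace{2ex}}

\title{The list chromatic number of graphs with a given clique number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every $K_r$-free graph with maximum degree $\D$ has list chromatic
number $O(\D\ln r/\ln\D)$, where the implied constant is absolute. Up to that
constant, this is best possible for all $3\le r\le\D+1$.
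\end{abstract}

\section{Introduction}

We determine the largest possible list chromatic number of a $K_r$-free graph with
maximum degree $\D$, up to a factor that depends on neither $r$ nor $\D$.

Recall that $\chi_\ell(G)\le q$ if $G$ can be properly coloured from any lists of
$q$ colours placed on its vertices. Sharpening results of Johansson~\cite{aj},
Molloy~\cite{mm} proved that $\chi_\ell\le(1+o(1))\D/\ln\D$ for triangle-free
graphs, and that $\chi_\ell\le200r\D\ln\ln\D/\ln\D$ for $K_r$-free graphs. We
replace $r\ln\ln\D$ by $\ln r$.

\begin{theorem}\label{mt}
There is an absolute constant $C$ such that, for all $r\ge3$ and $\D\ge2$, every
$K_r$-free graph $G$ with maximum degree at most $\D$ satisfies
\[\chi_\ell(G)\le C\,\frac{\D\ln r}{\ln\D}.\]
\end{theorem}

This has the right order throughout the range in which forbidding $K_r$ is a
restriction, even for ordinary colouring.

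\begin{theorem}\label{mt2}
For all $3\le r\le\D+1$ there is a $K_r$-free graph $G$ with maximum degree at most
$\D$ and $\chi(G)\ge|V(G)|/\alpha(G)\ge\D\ln(r-1)/(72\ln\D)$.
\end{theorem}

For fixed $r$, the $\ln\ln\D$ in Molloy's bound was recently removed by
OpenAI~\cite{oa2}, who proved a bound of $O_r(\D/\ln\D)$ and so settled a conjecture
of Alon, Krivelevich and Sudakov~\cite{aks}. For large $r$, Bonamy, Kelly, Nelson and
Postle~\cite{bknp} obtained $72\D\sqrt{\ln r/\ln\D}$. Theorem~\ref{mt} gives the
correct dependence on $r$ in the first result and removes the square root from the
second.

To our knowledge the bound is new even for a single independent set. Applied to the
vertices of degree at most $2d$, it shows that a $K_r$-free graph with $n$ vertices
and average degree $d\ge2$ has
\[\alpha(G)=\Omega\left(\frac nd\cdot\frac{\ln d}{\ln r}\right).\]
Ajtai, Erd\H os, Koml\'os and Szemer\'edi~\cite{aeks} conjectured that
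$\alpha(G)\ge c_rn\ln d/d$, and this was proved in~\cite{oa1}. Kang~\cite{rk} obtained
$c_r=\Omega(1/r)$, and Davies, Dhawan, Methuku, Nguyen and Seo~\cite{ddmns} extended
that bound to fractional colouring. For large $r$, Bansal, Gupta and
Guruganesh~\cite{bgg} proved $\alpha(G)=\Omega(\frac nd\sqrt{\ln d/\ln r})$.

We make no attempt to optimize $C$; the proof gives $C=10^{16}$. In particular we do
not improve Molloy's leading constant for $r=3$. Also, the bounds of~\cite{oa2,bknp}
hold for correspondence colouring, and our proof does not extend to that setting.

The proof in~\cite{oa1} reweights the vertices until triangles are scarce, and then
chooses vertices greedily. Reweighting relies on passing from a dense set to a much
sparser subset, which costs a factor exponential in $r$. Our main new step is to
leave dense sets as they are. We allow the chosen vertices to span edges inside them,
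at a penalty, and we remove these edges afterwards by resampling. Two random vertices
of a $K_r$-free graph are non-adjacent with probability at least $1/r$, and this lets
us remove an edge for $O(\ln r)$ units of entropy. A second new step turns random
independent sets of high entropy into a list colouring in a single pass.

Several ingredients come from earlier work. Our potential extends the
entropy-minus-edges potential of Davies~\cite{ed} and~\cite{oa1}. The plan of using
optimality to bound the weight between two sets, and then bounding triangles through
the entropy of walks in neighbourhoods, is from~\cite{oa1}.
Lemmas~\ref{lpart}, \ref{ltri} and~\ref{lcross}(a,b) are adaptations of that
argument; our triangle lemma needs only one short walk and no vertex splitting.
Updating weights so as to preserve their expectations goes back to
Johansson~\cite{aj}; see also~\cite{ms}. Brouwer's theorem was used to equalize the
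inclusion probabilities of a local sampling rule by Deng, Tang and Yang~\cite{dty}.
The last step of our colouring follows~\cite{mm}.

\section{Preliminary tools}

We write $N_v$ for the neighbourhood of $v$, and $N^t(v)$ for the set of vertices at
distance at most $t$ from $v$. Given vertex weights $w_v\ge0$, we set
\[w(A)=\sum_{v\in A}w_v,\qquad e(A,B)=\sum_{a\in A}\ \sum_{b\in B\cap N_a}w_aw_b,
\qquad e(A)=\tfrac12e(A,A).\]
The weight of a triangle is the product of its vertex weights.

\medskip\noindent
{\bf The Lov\'asz Local Lemma}~\cite{el} {\em Consider finitely many events, each of
probability at most $p$ and each mutually independent of all but $d$ of the others.
If $ep(d+1)\le1$ then with positive probability none of them occurs.}

\medskip\noindent
{\bf The Motzkin--Straus Theorem}~\cite{mos} {\em If $a_u\ge0$ for each vertex $u$ of
a $K_r$-free graph, then the sum of $a_ua_v$ over all ordered pairs $(u,v)$ that are
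equal or non-adjacent is at least $(\sum_ua_u)^2/(r-1)$.}

\medskip
We write $H$ for Shannon entropy in natural units, and
$\eta(p)=-p\ln p-(1-p)\ln(1-p)$. Let $f$ be a nonnegative function on the subsets of
a finite set, and let $I$ be a random subset with $f(I)>0$. The {\em free energy} of
$I$ is $H(I)+\ex\ln f(I)$. To {\em resample $U$ from $f$} is to keep $I\setminus U$
and replace $I\cap U$ by a set $S\subseteq U$, chosen with probability proportional
to $f((I\setminus U)\cup S)$. The chain rule and Jensen's inequality give:

\begin{observation}\label{ores}
The free energy of $I$ is at most
$H(I\setminus U)+\ex\ln\sum_{S\subseteq U}f((I\setminus U)\cup S)$. After $U$ is
resampled from $f$, it is equal to this quantity.
\end{observation}

The next lemma uses the neighbourhood argument of~\cite{aeks}.

\begin{lemma}\label{lpart}
Let $0<\xi<1$. The vertex set $A$ of a $K_r$-free graph with positive weights can be
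partitioned into sets $A_l$ such that $e(A_l)\le\xi w(A_l)^2$ for each $l$, and
\[\sum_lw(A_l)\ln\frac{w(A)}{w(A_l)}\le\left(1+r\ln\frac1\xi\right)w(A).\]
\end{lemma}

\proofstart If $e(S)>\xi w(S)^2$ then some $v\in S$ has $w(N_v\cap S)>\xi w(S)$, and
we replace $S$ by $N_v\cap S$. This can happen fewer than $r$ times. So every
nonempty $S$ has a subset $S'$ with $w(S')\ge\xi^rw(S)$ and $e(S')\le\xi w(S')^2$.
Remove such subsets $A_1,A_2,\ldots$ until nothing is left. Scale so that $w(A)=1$,
and let $y_l$ be the weight remaining just before $A_l$ is removed. Then
$w(A_l)\ge\xi^ry_l$ and $\sum_lw(A_l)\ln(1/y_l)\le\int_0^1\ln(1/y)\,dy=1$.
\proofend

Given a positive function $\phi$ on the edges, let $e_\phi(A,B)$ be $e(A,B)$ with
each term multiplied by $\phi(ab)$.

\begin{lemma}\label{ltri}
Let $G$ have positive vertex weights and let $0<\theta\le\frac12$. Suppose that
\[e_\phi(A,B)\le\tfrac13\theta^2x^{1/8}w(A)\]
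whenever $x\ge1/\theta$, $w(A)\ge\theta$, $w(B)\le x$, and $A\cup B\subseteq N^2(y)$
for some vertex $y$. Then the triangles $abc$ with $\phi(ab)\phi(bc)\phi(ca)\ge1$
have total weight at most $\theta\,e(V(G))$.
\end{lemma}

\proofstart Start with the family of these triangles. The {\em link} of an edge is
the set of vertices that complete it to a member of the current family. While some
edge $uv$ has a nonempty link of weight less than $\theta$, delete all members
containing $uv$; they have weight less than $\theta w_uw_v$. If the family becomes
empty then we are done. So assume that it does not, and that every nonempty link has
weight at least $\theta$.

Choose an ordered triangle $(z,y_1,y_2)$ from the family, in proportion to its
weight. Then choose $y_0$ from the link of $zy_1$ and $y_3$ from the link of $zy_2$,
independently and in proportion to $w$. Each triple $(z,y_i,y_{i+1})$ has the same
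symmetric distribution. For a random vertex $X$, put
$\tH(X\mid Y)=H(X\mid Y)+\ex\ln(w_X/\theta)$; for a pair of vertices, add both
correction terms. Then $\tH$ obeys the chain rule and does not increase under
conditioning. Set
\[H_1=\tH(y_2\mid z,y_1),\qquad H_2=\tH(y_3\mid z,y_1).\]
The bound on the links gives $H_1\ge0$, and $H_2\ge\tH(y_3\mid z,y_1,y_2)=H_1$.

The quadruples $(z,y_1,y_0,y_2)$ and $(z,y_2,y_1,y_3)$ each consist of an edge and
two independent samples from its link. They have the same distribution, which is
symmetric in the first two coordinates. Hence
$\tH(y_2\mid y_0,y_1)=\tH(y_3\mid y_1,y_2)=H_2$. Also, $y_0$ is independent of
$(y_2,y_3)$ given $(z,y_1)$, so
\[\tH(y_2\mid y_0,y_1,y_3)\ge\tH(y_2\mid z,y_1,y_3)=2H_1-H_2\ge-H_2.\]
Therefore
\[\tH(y_3\mid y_0,y_1)=\tH(y_2,y_3\mid y_0,y_1)-\tH(y_2\mid y_0,y_1,y_3)\le3H_2.\]

Let $\psi(y)=\theta\,\pr(y_3=y\mid y_0,y_1)/w_y$. We have $\psi\le1$,
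$\sum_yw_y\psi(y)=\theta$ and $\ex\ln\psi(y_3)\ge-3H_2$. By symmetry,
$\ex\ln\phi(zy_3)\ge0$. Since $\tH(y_3\mid z,y_0,y_1)=H_2$, Jensen's inequality
yields
\begin{equation}\label{ejen}
0\le H_2+\ex\ln\left(\phi(zy_3)\psi(y_3)^{1/4}\right)
\le\ln\ex\sum_{y\in N_z}\frac{w_y}{\theta}\,\phi(zy)\psi(y)^{1/4}.
\end{equation}
Now condition on $y_0,y_1$. The vertex $z$ is distributed in proportion to $w$ on
the link $A$ of $y_0y_1$. For $0<s<1$, the set $B_s=\{y:\psi(y)\ge s^4\}$ lies in
$N^2(y_1)$ and has weight at most $\theta s^{-4}$. Using the hypothesis with
$x=s^{-4}/\theta$, the conditional expectation of the sum in~(\ref{ejen}) is
\[\frac1{\theta w(A)}\int_0^1e_\phi(A,B_s)\,ds\le\frac13\int_0^1s^{-1/2}\,ds=\frac23.\]
This contradicts~(\ref{ejen}).
\proofend

\section{Independent sets of high entropy}\label{sind}

Fix $r\ge3$ and set
\[M=r^{30},\qquad\g=M^{-3000},\qquad\epsilon=\frac{\g}{2r},\qquad
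\beta=\ln\frac1\epsilon\le10^5\ln r.\]
Fix an integer $D\ge1/\g$ and set $\la=D^{-2/3}$.

We say that a procedure has {\em radius} $R$ if it gives the vertices independent,
identically distributed seeds, and whether $v$ is in its output depends only on the
isomorphism type of the seeded subgraph induced by $N^R(v)$, rooted at $v$. The goal
of this section is:

\begin{lemma}\label{lcore}
There is a procedure of radius $D^{33}$ which, on every $K_r$-free graph $G$ with $n$
vertices and maximum degree at most $D$, returns an independent set $I$ with
\[H(I)+\ex|I|\ln\la\ge\frac{n\ln^2D}{200\beta D}.\]
\end{lemma}

\subsection{Soft edges}

Give each vertex an independent uniform {\em type} from $\{1,\ldots,M\}$, and write
$U_i$ for the set of vertices of type $i$ in $U$. A pair of vertices, or an edge, is
{\em mixed} if its two types differ.

We will keep a list $\cc$ of vertex sets called {\em clusters}. An edge is {\em soft}
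if it is mixed and lies in a cluster; all other edges are {\em hard}. Put
\[X_U(I)=\sum_{i<j}|I\cap U_i||I\cap U_j|+M|I\cap U|.\]
Set $f_\cc(I)=0$ if $I$ spans a hard edge, and otherwise
\[f_\cc(I)=\la^{|I|}\,\epsilon^{|E(G[I])|}\prod_{U\in\cc}e^{-\g X_U(I)}.\]
So a cluster lets us use its mixed edges, and charges for each vertex and each mixed
pair that we take from it. The next lemma says that this trade is never profitable.
It is the source of the factor $\ln r$.

\begin{lemma}\label{lhard}
For every list $\cc$, every set $U$, and every set $J$ disjoint from $U$,
\[\sum_{S\subseteq U}f_{\cc+U}(J\cup S)\le\sum_{S\subseteq U}f_\cc(J\cup S).\]
\end{lemma}

\proofstart We may assume that $f_\cc(J)>0$, as otherwise both sides vanish. Call an
edge {\em new} if it is soft for $\cc+U$ but not for $\cc$. For $0\le s\le1$, define
$f_s$ in the same way as $f_{\cc+U}$, except that each new edge contributes
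$s\epsilon$ and the added cluster contributes $e^{-s\g X_U}$. Let
$F(s)=\sum_{S\subseteq U}f_s(J\cup S)$. We must show that $F(1)\le F(0)$.

Fix $s>0$, choose $S$ in proportion to $f_s(J\cup S)$, and let $Y$ be the number of
new edges in $S$. Then
\begin{equation}\label{eder}
F'(s)/F(s)=\ex Y/s-\g\,\ex X_U(S).
\end{equation}
For $u\in U\setminus S$ let $a_u=f_s(J\cup S\cup\{u\})/f_s(J\cup S)$. Set
$A_i=\sum_{u\in U_i\setminus S}a_u$ and $n_i=|S\cap U_i|$. The function $f_s$ is a
product of one factor for each vertex and one for each pair, all at most 1. The factor
for a new edge is at most $s\epsilon$, and the factor for two non-adjacent vertices
of the same type is exactly 1.

Fix $i\ne j$. By deleting the two ends of an edge from $S$, we see that the expected
number of new edges between $S_i$ and $S_j$ is at most $s\epsilon\,\ex(A_iA_j)$. Since
$a_u\le1$, the Motzkin--Straus Theorem gives
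\[A_i^2\le r\left(\sum_ua_u+\sum_{(u,v)}a_ua_v\right),\]
where the sums are over the vertices, and the ordered pairs of distinct non-adjacent
vertices, of $U_i\setminus S$. Multiply by $t=(n_j+1)/(n_i+1)$ and take expectations.
Adding $u$, or $u$ and $v$, to $S$ shows that
\[\ex\left(t\sum_ua_u\right)=\ex\left((n_j+1)\mathbf 1_{n_i\ge1}\right),\qquad
\ex\left(t\sum_{(u,v)}a_ua_v\right)=\ex\left(n_i(n_j+1)\mathbf 1_{n_i\ge2}\right).\]
Thus $\ex(tA_i^2)\le2r\,\ex(n_i(n_j+1))$, and likewise
$\ex(A_j^2/t)\le2r\,\ex(n_j(n_i+1))$. As $2A_iA_j\le tA_i^2+A_j^2/t$, we obtain
$\ex(A_iA_j)\le r\,\ex(2n_in_j+n_i+n_j)$. Summing over $i<j$ gives
$\ex Y\le2rs\epsilon\,\ex X_U(S)$. So~(\ref{eder}) is at most 0.
\proofend

\noindent{\bf Remark} The proof needs non-adjacent pairs of the same type to be free
of charge, however many clusters contain them. This is why we have types. Edges
within a type stay hard, but they form only a $1/M$ fraction of all edges.

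\subsection{Our algorithm}

A {\em state} consists of a list $\cc$, a set $J$ of {\em chosen} vertices with
$f_\cc(J)>0$, a set $W$ of {\em active} vertices disjoint from $J$, and weights
$w_v\in[0,\la]$ which are zero outside $W$. For $v\in W$ we put
$\la_v=f_\cc(J\cup\{v\})/f_\cc(J)\le\la$, and we require $w_v=0$ when $\la_v=0$. Let
$R_v$ be the set of active vertices joined to $v$ by hard edges.

The {\em price} $\pi(u,v)$ of a pair of distinct vertices is the sum of two parts:
\begin{itemize}
\item $M$ for an edge within a type, $3\beta$ for a hard mixed edge, $2\beta$ for a
soft edge, and 0 for a non-edge;
\item if the pair is mixed, $2\g$ for each cluster that contains it.
\end{itemize}
The first part lies between 4 and $M$ for every edge. A pair that is not a hard edge
contributes the factor $e^{-\pi(u,v)/2}$ to $f_\cc$. We define the {\em cost} and the
{\em potential} of a state by
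\[\ce=\sum_{\{u,v\}}\pi(u,v)w_uw_v+\g M\sum_{U\in\cc}w(U),\qquad
\Psi=\ln f_\cc(J)+\sum_{v\in W}w_v\ln\frac{e\la_v}{w_v}-\ce,\]
where a term with $w_v=0$ is zero. The function $t\ln(e\la_v/t)$ has maximum $\la_v$
and decreases for $t\ge\la_v$. This gives:

\begin{observation}\label{ocap}
Each vertex contributes at most $\la$ to the middle term of $\Psi$. If a weight
exceeds $\la$, then lowering it to $\la$ does not decrease $\Psi$.
\end{observation}

We use two moves.

\begin{quote}
{\bf IMPROVE}($z$). Change the weights of the active vertices in $N^3(z)$, and add at
most one cluster $U\subseteq N^2(z)\cap W$, so as to maximize $\Psi$. We call $z$ the
{\em centre} of $U$.

{\bf DECIDE}($v$), for active $v$. Let $p_v=w_v$, and make $v$ inactive. With
probability $p_v$, add $v$ to $J$ and set all weights in $R_v$ to 0. Otherwise,
divide those weights by $1-p_v$ and cap them at $\la$.
\end{quote}

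Let $g(z)\ge0$ be the amount by which IMPROVE($z$) would increase $\Psi$ in the
current state. Ties are broken lexicographically, using a random order of the
vertices that is read from the seeds. The algorithm has two phases.

\begin{quote}
{\bf Forward phase.} Start with $\cc$ and $J$ empty, and with every vertex active and
of weight $w_0=\ln D/(16\beta D)$. Carry out $T=\lceil4D^{30}\ln D\rceil$ rounds. In
each round, each vertex independently volunteers for IMPROVE with probability
$D^{-21}$, for DECIDE with probability $D^{-30}$, and otherwise for neither. A
volunteer makes its move if there is no other volunteer within distance 20. (DECIDE
does nothing at an inactive vertex.)

{\bf Backward phase.} Set $I=J$. For $t=T,\ldots,1$, and for each cluster $U$ created
in round $t$, remove $U$ from $\cc$ and then resample $U$ from $f_\cc$. Return $I$.
\end{quote}

At the end $\cc$ is empty and $f_\cc(I)>0$, so $I$ is independent. Clusters have
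diameter at most 4. So if we expand $\ln f_\cc(J)$ and each $\ln\la_v$ as sums, then
every term of $\Psi$ involves vertices at distance at most 4 from each other. It
follows that the moves of one round do not interact, and that their effects on $\Psi$
add. The same is true of the resamplings for one round. Each step of either phase
looks a distance of at most 30, so the algorithm has radius at most $60T\le D^{33}$.

\subsection{Weight bounds}

In this subsection we fix a state. The danger in DECIDE($z$) is that the weights in
$R_z$ rise together. This is measured by
\[\Gamma=\sum_zw_z\sum_{\{u,v\}\subseteq R_z}\pi(u,v)w_uw_v.\]
We will show that $\Gamma$ is small unless IMPROVE has a lot to gain. Call $z$
{\em good} if $g(z)\le D^{-2}$, and {\em bad} otherwise. Let $e^*$ be defined in the
same way as $e$, but counting only hard mixed edges.

\begin{lemma}\label{lcross}
Let $z$ be good, let $A,B\subseteq N^3(z)$, and suppose that every vertex of $A$ is
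good. If $x\ge2$, $w(A)\ge\max(D^{-2},1/x)$ and $w(B)\le x$, then:
\begin{enumerate}
\item[(a)] $e(A,B)\le M^{-1/2}x^{1/8}w(A)$, if all of $A\cup B$ has the same type;
\item[(b)] $e(A,B)\le M^3x^{1/8}w(A)$;
\item[(c)] $e^*(A,B)\le M^{-22}x^{1/8}w(A)$.
\end{enumerate}
\end{lemma}

\proofstart We discard vertices of weight zero. A set of weight greater than 2 can be
split into parts with weights in $[\frac12,2]$, so we may assume that $w(A)\le2$.

{\em Parts (a) and (b):} Fix types $i,j$, possibly equal, with $A_i\ne\emptyset$. Put
$P=A_i$, $Q=B_j\setminus P$, $p=(Mx)^{-3}$ and $\xi=(Mx)^{-6}$. Split $P$ into parts
$P^{(l)}$ using Lemma~\ref{lpart}. We change the weights at random, as follows. With
probability $p_l=p\,w(P^{(l)})/w(P)$, divide the weights in $P^{(l)}$ by $p_l$ and
set the other weights in $P\cup Q$ to 0. With the remaining probability $1-p$, divide
the weights in $Q$ by $1-p$ and set those in $P$ to 0.

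Every weight keeps its expectation. So the only terms of $\ce$ whose expectations
change are those for pairs inside $P\cup Q$. The pairs between $P$ and $Q$ now cost
nothing. Inside $P$, and inside $Q$, only edges have a price, and that price is $M$.
The expected cost inside $P$ becomes $\sum_lMe(P^{(l)})/p_l\le M\xi w(P)^2/p$, and the
expected cost inside $Q$ grows by $Me(Q)p/(1-p)\le pMx^2$. The middle term of $\Psi$
falls in expectation by
\[\sum_lw(P^{(l)})\ln\frac1{p_l}+w(Q)\ln\frac1{1-p}
\le w(A)\bigl(1+(6r+3)\ln(Mx)\bigr)+2px.\]
Since $z$ is good, Observation~\ref{ocap} shows that no outcome increases $\Psi$ by
more than $D^{-2}$. Also $M\xi w(P)^2/p+pMx^2+2px\le1/x$. Therefore
\begin{align*}
Me(P)+\sum_{a\in P,\,b\in Q}\pi(a,b)w_aw_b
&\le D^{-2}+\frac1x+w(A)\bigl(1+(6r+3)\ln(Mx)\bigr)\\
&\le8r\ln(Mx)\,w(A)\ \le\ \tfrac12M^{1/2}x^{1/16}w(A).
\end{align*}
The last step uses $\ln(Mx)\le2x^{1/16}\ln M$. If $i=j$ then
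$e(A_i,B_j)\le2e(P)+e(P,Q)\le M^{-1/2}x^{1/16}w(A)$, which proves (a). If $i\ne j$
then $e(A_i,B_j)\le M^{1/2}x^{1/16}w(A)$. Summing over $i$ and $j$ gives the
following stronger form of (b):
\begin{equation}\label{eb}
e(A,B)\le M^3x^{1/16}w(A).
\end{equation}

{\em Part (c):} If $x\ge M^{400}$ then this follows from~(\ref{eb}), so assume that
$x<M^{400}$. For an edge $ab$ with $a\in A$ and $b\in B$, let
$U=(A\cap N_b)\cup(B\cap N_a)\subseteq N^2(a)$. Adding $U$ as a cluster, with no change
of weights, would increase $\Psi$ by at least
$\beta e^*(U)-\g w(U)^2-2\g Mw(U)$. Since $a$ is good, $D^{-2}\le\g$ and $w(U)\le2x$,
we get $e^*(U)\le3\g Mx^2$.

Consider the sum of $w_aw_{a'}w_bw_{b'}$ over all $a,a'\in A$ and $b,b'\in B$ such that
$ab$, $ab'$, $a'b$, $a'b'$ are hard mixed edges. By fixing $ab$ first, we see that it
is at most $6\g Mx^2e^*(A,B)$. By two applications of Cauchy--Schwarz, it is at least
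$e^*(A,B)^4/(w(A)w(B))^2$. So $e^*(A,B)^3\le24\g Mx^4$, and
\[e^*(A,B)\le3(\g M)^{1/3}x^{7/3}w(A)\le M^{-22}w(A).\]
\proofend

\begin{lemma}\label{lgamma}
In every state, $\Gamma\le\frac14\ce+D^8\sum_zg(z)$.
\end{lemma}

\proofstart Let $b$ be the number of bad vertices, so $b\le D^2\sum_zg(z)$. We treat
the two parts of the price separately.

{\em The first part.} The contribution to $\Gamma$ comes from triangles $zuv$ in which
$zu$ and $zv$ are hard. Each contributes at most $3M$ times its weight, and each
either lies within one type or has a hard mixed edge. The triangles that contain a bad
vertex contribute at most $D^3b$. For the others, we apply Lemma~\ref{ltri} twice to
the good vertices of positive weight.

First apply it within each type, with $\phi=1$ and $\theta=1/100$. The hypothesis
holds by Lemma~\ref{lcross}(a). Edges within a type have price $M$, so these triangles
contribute at most $0.03\ce$.

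Next apply it with $\theta=M^{-2}$, taking $\phi=M^{16}$ on hard mixed edges and
$\phi=M^{-8}$ on the other edges. The hypothesis holds by Lemma~\ref{lcross}(b,c),
since $M^{-5}+M^{-6}\le\frac13M^{-4}$. So the triangles with a hard mixed edge have
weight at most $M^{-2}e(V(G))$, and they also contribute at most $0.03\ce$.

{\em The second part.} Let $U$ be a cluster with centre $c$, and put $a_i=w(U_i)$. Let
$\Gamma_U$ be its contribution to $\Gamma$. Its contribution to $\ce$ is
\[\ce_U=2\g\sum_{i<j}a_ia_j+\g Mw(U).\]
Suppose first that every vertex of $N^2(c)$ is good. Let $d_i(z)=w(N_z\cap U_i)$, and
let $d_i^*(z)$ be the part of this weight that is joined to $z$ by hard mixed edges.
We claim that
\begin{equation}\label{esq}
\sum_zw_zd_i(z)^2\le M^4(a_i+a_i^2),\qquad
\sum_zw_zd_i^*(z)^2\le M^{-20}(a_i+a_i^2).
\end{equation}
If $a_i<D^{-2}$ then both sums are at most $Da_i^2\le a_i/D$, which suffices.
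Otherwise, let $B_s=\{z:d_i(z)>sa_i\}\subseteq N^3(c)$ for $0<s<1$, and let $K=M^3$.
Lemma~\ref{lcross}(b), with $x=\max(2,1/a_i,w(B_s))$, gives $s\,w(B_s)\le Kx^{1/8}$.
So $w(B_s)\le(2+1/a_i)K/s+(K/s)^{8/7}$, and
\[\sum_zw_zd_i(z)^2=a_i^2\int_0^12s\,w(B_s)\,ds\le(4K+3K^{8/7})(a_i+a_i^2).\]
The same calculation applies to $d_i^*$, with $K=M^{-22}$. This proves~(\ref{esq}).

In any mixed pair from $R_z$, at least one vertex is joined to $z$ by a hard mixed
edge. Note that
$\sqrt{(a_i+a_i^2)(a_j+a_j^2)}=\sqrt{(a_i+a_ia_j)(a_j+a_ia_j)}\le\frac12(a_i+a_j)+a_ia_j$.
So Cauchy--Schwarz and~(\ref{esq}) give
\[\Gamma_U\le2\g\sum_{i\ne j}\sum_zw_zd_i^*(z)d_j(z)
\le2\g M^{-8}\sum_{i\ne j}\left(\frac{a_i+a_j}2+a_ia_j\right)\le2M^{-8}\ce_U.\]

There are at most $2D^2b$ other centres $c$. For these we use $\Gamma_U\le D\ce_U$,
which holds because two vertices have at most $D$ common neighbours. IMPROVE($c$)
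could set all the weights in $N^2(c)$ to 0. So, by Observation~\ref{ocap}, the sum of
$\ce_U$ over the clusters with centre $c$ is at most
$g(c)+\la|N^2(c)|\le g(c)+D^2$.

Altogether, $\Gamma\le(0.06+2M^{-8})\ce+D\sum_zg(z)+(D^3+2D^5)b$. The lemma follows.
\proofend

\subsection{Proof of Lemma~\ref{lcore}}

\begin{lemma}\label{lsub}
Let $\Psi'$ be the sum of $\Psi$ and of $\eta(p_v)+p_v^2$ over all inactive vertices
$v$. The expected change in $\Psi'$ in a round of the forward phase, given the past,
is nonnegative.
\end{lemma}

\proofstart Consider DECIDE($v$), and write $p=w_v$. By Observation~\ref{ocap} we may
ignore the cap. The expected changes in $\Psi'$ are as follows.
\begin{itemize}
\item The terms $\ln f_\cc(J)$, $w_v\ln(e\la_v/w_v)$ and $\eta(p)+p^2$ together change
by $\eta(p)+p^2+p\ln p-p=-(1-p)\ln(1-p)-p(1-p)\ge0$.
\item For $u\in R_v$, the term $w_u\ln(e\la_u/w_u)$ changes by $w_u\ln(1-p)$. This is
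at least $-2pw_u\ge-\frac12\pi(u,v)pw_u$.
\item For any other active $u$, choosing $v$ multiplies $\la_u$ by $e^{-\pi(u,v)/2}$.
So its term changes by $-\frac12\pi(u,v)pw_u$.
\item The terms of $\ce$ that involve $w_v$ disappear. The expected cost of each pair
inside $R_v$ is multiplied by $1/(1-p)\le1+2p$. The other terms of $\ce$ keep their
expectations.
\end{itemize}
So the expected change is at least $\ce_v-2\Gamma_v$, where
\[\ce_v=\frac12\sum_u\pi(u,v)w_uw_v+\g Mw_v\,|\{U\in\cc:v\in U\}|,\qquad
\Gamma_v=w_v\sum_{\{u,u'\}\subseteq R_v}\pi(u,u')w_uw_{u'}.\]
Note that $\sum_v\ce_v=\ce$ and $\sum_v\Gamma_v=\Gamma$. A volunteer makes its move
with probability at least $1-2D^{20}\cdot2D^{-21}\ge\frac12$. Hence the expected change
in a round is at least
\[\tfrac12D^{-21}\sum_zg(z)+D^{-30}\left(\tfrac12\ce-2\Gamma\right),\]
and this is nonnegative by Lemma~\ref{lgamma}.
\proofend

\noindent{\bf Proof of Lemma~\ref{lcore}\hspace{2em}} Initially, each edge has
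expected price at most $1+3\beta\le4\beta$, and $\ln(\la/w_0)\ge\frac14\ln D$. So the
initial potential has expectation at least
\[\tfrac14nw_0\ln D-2\beta Dnw_0^2=\frac{n\ln^2D}{128\beta D}.\]
At the end of the forward phase, $\Psi\le\ln f_\cc(J)+|W|$, and each vertex is still
active with probability at most $(1-D^{-30}/2)^T\le D^{-2}$.

Let $\Sigma$ record the types, the tie-breaking order, and the volunteers in all
rounds. Given $\Sigma$, we know which vertices are decided in each round, and each
$p_v$ is determined by the earlier decisions. So the chain rule gives
$H(J\mid\Sigma)=\ex\sum_{v\notin W}\eta(p_v)$. By Lemma~\ref{lsub}, the backward phase
begins with
\begin{equation}\label{efree}
H(I\mid\Sigma)+\ex\ln f_\cc(I)\ge\frac{n\ln^2D}{128\beta D}-n\la^2-nD^{-2}
\ge\frac{n\ln^2D}{200\beta D}.
\end{equation}

We claim that the left side of~(\ref{efree}) never decreases during the backward
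phase. Let $W_t$ and $J_t$ be the active and chosen sets at the start of round $t$.
The set $W_t$ is determined by $\Sigma$. The clusters created up to and including
round $t$ are determined by $\Sigma$ and $J_t$. All clusters created in round $t$ or
later lie inside $W_t$, so $I\setminus W_t=J_t$ while we treat a cluster $U$ from
round $t$. Condition on $\Sigma$ and $I\setminus W_t$. This fixes both $U$ and the
current list, and the claim follows from Observation~\ref{ores} and
Lemma~\ref{lhard}.

At the end we have $f_\cc(I)=\la^{|I|}$, and $H(I)\ge H(I\mid\Sigma)$.
\proofend

\section{List colouring}

We now prove Theorem~\ref{mt}. We may assume that $\D\ge r^{10^7}$, since otherwise
the bound with $C=10^{16}$ exceeds $\D+1$. We keep the constants of
Section~\ref{sind}, and set
\[D=\lfloor\D^{1/100}\rfloor,\qquad p=\frac D{8\D},\qquad
k=\left\lfloor\frac1{\la p}\right\rfloor,\qquad
m=\left\lceil\sqrt\D\right\rceil,\qquad\rho=\frac{\ln\D}{10^{10}\beta\D}.\]
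Note that $D\ge1/\g$ and $k\ge\D^{0.99}$. We will colour from lists of size
\[q=\lceil4/\rho\rceil\le10^{16}\,\D\ln r/\ln\D.\]

The plan is to begin with one random independent set for each colour. These sets only
hold space. We then pass through the graph once, and each vertex leaves all the sets
and rejoins some for which it is eligible. The high entropy of the sets will ensure
that it has many to choose from.

\subsection{Sampling one colour}

The following procedure takes a $K_r$-free graph $F$ whose vertices are partitioned
into independent {\em classes} $S_1,\ldots,S_{m+1}$.

\begin{quote}
{\bf SAMPLE}($F$). Keep each vertex independently with probability $p$. Discard the
kept vertices that have more than $D$ kept neighbours. Apply Lemma~\ref{lcore} to the
graph induced by the rest, obtaining $I$.

{\em Mark} each vertex of $F$ independently with probability $1/k$. For
$t=1,\ldots,m+1$, call $v\in S_t$ {\em free} if it has no neighbour in the current set
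$I$, and replace $I\cap S_t$ by the set of marked free vertices of $S_t$. Return $I$.
\end{quote}

\begin{lemma}\label{lavg}
If $F$ has $n$ vertices and average degree at most $4\D$, then the output of
SAMPLE($F$) satisfies $\ex|I|\ge8\rho n$.
\end{lemma}

\proofstart Let $X$ be the set of kept vertices. By Markov's inequality, the expected
number that are discarded is at most $4p^2\D n/D=pn/2$. So the set $I$ given by
Lemma~\ref{lcore} satisfies
\[H(I\mid X)+\ex|I|\ln\la\ge\frac{pn}2\cdot\frac{\ln^2D}{200\beta D}
\ge\frac{n\ln^2\D}{10^8\beta\D}.\]
The difference $H(I)-H(I\mid X)$ is the expected relative entropy of the distribution
of $X$ given $I$, with respect to the distribution of $X$. Given $I$, the set $X$ is
confined to the event $X\supseteq I$, whose original probability is $p^{|I|}$. So this
difference is at least $\ex|I|\ln(1/p)$. Since $1/(k-1)\ge\la p$, we obtain
\[H(I)+\ex|I|\ln\frac1{k-1}\ge\frac{n\ln^2\D}{10^8\beta\D}=100\rho n\ln\D.\]

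Step $t$ of the final loop resamples $S_t$ from the function that equals
$(k-1)^{-|I|}$ on independent sets and 0 elsewhere. By Observation~\ref{ores}, the
last inequality therefore holds for the output as well. Hence
$\eta(\ex|I|/n)\ge H(I)/n\ge100\rho\ln\D$. On the other hand, for $y\le8\rho$ we have
$\eta(y)\le8\rho\ln(e/8\rho)\le24\rho\ln\D$.
\proofend

We need a bound for every vertex, not just on average. To get one, we make extra
copies of the vertices that are doing badly, in a construction of Zykov type. Given
integers $h(v)\ge0$, let $F[h]$ have a vertex $(v,\sigma)$ for each $v\in V(F)$ and
each binary string $\sigma$ of length $h(v)$. Join $(u,\sigma)$ to $(v,\sigma')$ if
$uv\in E(F)$ and one of the two strings is a prefix of the other. (Equal strings
count.) Each copy of $v$ goes in the class of $v$. The projection to $F$ is a
homomorphism, so $F[h]$ is $K_r$-free. We identify $v$ with $(v,0\cdots0)$; this makes
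$F$ an induced subgraph of $F[h]$.

\begin{lemma}\label{levery}
Suppose that $F$ has maximum degree at most $2\D$. We can choose $h$ at random, with
independent bounded coordinates, so that in SAMPLE($F[h]$) every vertex of $F$ is free
with probability at least $k\rho$.
\end{lemma}

\proofstart For fixed $h$, the graph $F[h]$ has $\sum_v2^{h(v)}$ vertices, and its
number of edges is
\[\sum_{uv\in E(F)}\max(2^{h(u)},2^{h(v)})\le2\D\sum_v2^{h(v)}.\]
So Lemma~\ref{lavg} applies. Flipping the $i$th bit of every string that has one is an
automorphism that preserves the classes. So all copies of $v$ lie in the output with
the same probability $P_v(h)$, and
\[\sum_v2^{h(v)}P_v(h)\ge8\rho\sum_v2^{h(v)}.\]

Let $n=|V(F)|$ and choose an integer $Y$ with $2^Y>n/\rho$. Given $y\in[0,Y]^{V(F)}$,
round each $y_v$ independently to $h(v)\in\{\lfloor y_v\rfloor,\lceil y_v\rceil\}$ so
that $\ex h(v)=y_v$. Then $Q_v(y)=\ex P_v(h)$ is continuous in $y$. As
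$|h(v)-y_v|<1$, we have
\begin{equation}\label{ewt}
\sum_v2^{y_v}Q_v(y)\ge2\rho\sum_v2^{y_v}.
\end{equation}
Consider the map that replaces each $y_v$ by the point of $[0,Y]$ nearest to
$y_v+\rho-Q_v(y)$. By Brouwer's theorem it has a fixed point $y$. There,
$Q_v(y)\le\rho$ whenever $y_v>0$, and $Q_v(y)\ge\rho$ whenever $y_v<Y$. The first of
these facts and~(\ref{ewt}) give $\rho\sum_v2^{y_v}\le n$. So every $y_v$ is less than
$Y$, and every $Q_v(y)$ is at least $\rho$. Finally, whether $v$ is free does not
depend on its own mark, so $v$ is free with probability $kQ_v(y)$.
\proofend

\subsection{Our colouring procedure}

Let $G$ be as in Theorem~\ref{mt}, with a list of $q$ colours at each vertex.
Partition $V(G)$ into classes $S_1,\ldots,S_m$ so as to minimize the number of edges
inside classes. Then each vertex has at most $\D/m\le\sqrt\D$ neighbours in its own
class. Order the vertices class by class.

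Form $G^+$ by deleting the edges inside classes and adding a last class
$S_{m+1}=\{v':v\in V(G)\}$. The new vertex $v'$ has the same list as $v$, and is
joined to every neighbour of $v$ in $G$. It will record which colours $v$ could still
use at the end. The graph $G^+$ has a homomorphism to $G$, so it is $K_r$-free. Its
maximum degree is at most $2\D$.

For each colour $c$, let $F_c$ be the subgraph of $G^+$ induced by the vertices whose
lists contain $c$. Choose $h_c$ as in Lemma~\ref{levery}, and run SAMPLE($F_c[h_c]$).
We say that $c$ is {\em free at} $u\in V(G^+)$ if $u$ is free in this run. All colours
go through the classes together. Their random choices are independent, with one
exception, which concerns the marks on the vertices of $G$:

\begin{quote}
When we reach $v\in V(G)$, if at least $k$ colours are free at $v$, take the first $k$
of them in some fixed order and assign a uniformly chosen one to $v$. Mark $v$ in that
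colour, and leave it unmarked in the other $k-1$. All remaining marks on $v$ are
independent, each with probability $1/k$.
\end{quote}

We say that $v$ is {\em spoiled} if it is assigned the same colour as an earlier
neighbour in its own class. For $u\in V(G^+)$ and $v\in V(G)$ we define the
{\em flaws}
\begin{eqnarray*}
B_u&\equiv&\mbox{fewer than $k$ colours are free at $u$};\\
Z_v&\equiv&\mbox{at least $k$ neighbours of $v$ in $G$ are spoiled}.
\end{eqnarray*}

\begin{lemma}\label{lfinish}
If there are no flaws, then $G$ can be properly coloured from its lists.
\end{lemma}

\proofstart Every vertex of $G$ is assigned a colour. A vertex that is assigned $c$
joins the independent set for $c$ and stays there, so $c$ is not free at any of its
later neighbours in $G^+$. Thus uncolouring the spoiled vertices leaves a proper
partial colouring. For each $v$, at least $k$ colours are free at $v'$, and none of
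them was assigned to a neighbour of $v$. Since $v$ has fewer than $k$ spoiled
neighbours, we can finish greedily.
\proofend

\subsection{Probability bounds}

\begin{lemma}\label{lprob}
(a) $\pr(B_u)\le e^{-k/2}$.\quad (b) $\pr(Z_v)\le e^{-k/2}$.
\end{lemma}

\proofstart {\em Part (a):} Let $X_c$ be the indicator that $c$ is free at $u$. It is a
function of the random choices, including the marks, for colour $c$. First expose all
random choices other than the marks on the vertices of $G$. Then expose those marks,
one vertex at a time, in order. At each point, let $\Phi_c\in[1/e,1]$ be the
expectation of $e^{-X_c}$ given what has been exposed for colour $c$, computed as
though the remaining marks were independent. We claim that $\prod_c\sqrt{\Phi_c}$ is a
supermartingale.

When we reach $v$, we already know which colours are free at $v$. Exposing its marks
multiplies $\Phi_c$ by some $a_c$ if $v$ is unmarked in $c$, and by $a_cy_c^2$ if it is
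marked. Here $0<y_c\le\sqrt e$ and $1/a_c=1+(y_c^2-1)/k$. Each independent mark
multiplies $\prod_c\sqrt{\Phi_c}$ by a factor of expectation at most 1, by Jensen's
inequality. The $k$ linked marks, if there are any, multiply it by a factor of
expectation
\[\left(\prod_c\sqrt{a_c}\right)\frac1k\sum_cy_c
\le\prod_c\sqrt{a_c}\,e^{(y_c-1)/k}\le1,\]
where $c$ runs over those $k$ colours. The last step uses
$\ln(1+(y^2-1)/k)\ge2(y-1)/k$ for $0<y\le k-1$. To check this, note that the
difference of the two sides vanishes at $y=1$, and that its derivative has the sign of
$(y-1)(k-1-y)$. The claim follows.

The choices exposed first are independent for different colours. With independent
marks, Lemma~\ref{levery} gives $\pr(X_c=1)\ge k\rho$ for each of the $q$ colours in
the list of $u$. So the claim and Jensen's inequality yield
\[\ex\exp\left(-\tfrac12\sum_cX_c\right)
\le\bigl(1-(1-1/e)k\rho\bigr)^{q/2}\le e^{-k}.\]
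Part (a) now follows from Markov's inequality.

{\em Part (b):} Given everything that happens before we reach it, a vertex is spoiled
with probability at most $\sqrt\D/k$. So
$\pr(Z_v)\le\binom\D k(\sqrt\D/k)^k\le(e\D^{3/2}/k^2)^k\le e^{-k}$.
\proofend

\subsection{Proof of Theorem~\ref{mt}}

Attach to each $v\in V(G)$ all the random numbers used, in any colour, by $v$, by $v'$
and by their possible copies. These include the numbers that determine $h_c(v)$,
$h_c(v')$ and the linked marks on $v$. The collections attached to different vertices
are independent.

The projection of $F_c[h_c]$ to $G$ does not increase distances. So the first stage of
SAMPLE, at any copy of $v$ or $v'$, is determined by the collections within distance
$D^{33}+1$ of $v$ in $G$. Each class of the final loop adds at most 1 to this distance.
Hence $B_v$, $B_{v'}$ and $Z_v$ are determined by the collections within distance
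$D^{33}+m+5\le2\sqrt\D$ of $v$.

It follows that each flaw is mutually independent of all but at most $6\D^{4\sqrt\D}$
of the others. Since $k\ge\D^{0.99}$, Lemma~\ref{lprob} and the Local Lemma show that
with positive probability there are no flaws. Lemma~\ref{lfinish} completes the proof.
\proofend

\section{The lower bound}

For $r=3$, and for $r$ a power of $\D$, lower bounds of the required order are
classical consequences of random graph constructions. The following first moment
argument covers all $r$ at once.

\medskip\noindent{\bf Proof of Theorem~\ref{mt2}\hspace{2em}} Put $s=r-1$ and
$k=\lceil2\ln\D/\ln s\rceil$. Then $\D\le s^{k/2}$ and $k\le3\ln\D/\ln s$. Let $n$ tend
to infinity, with $r$ and $\D$ fixed. Take $4k^2n$ {\em points} and $\D n$ vertices.
Each vertex independently chooses a uniform set of $k$ points, and a uniform function
from that set to $\{1,\ldots,s\}$. Join two vertices if their functions disagree at
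some common point.

The functions of an independent set have a common extension to all the points. So the
probability that there is an independent set of size $t=12kn$ is at most
\[s^{4k^2n}\binom{\D n}ts^{-kt}\le s^{4k^2n}(\D s^{-k})^t\le s^{-2k^2n}=o(1).\]

Each vertex has expected degree at most $\D/4$, so the expected number of vertices of
degree greater than $\D$ is at most $\D n/4$. The expected number of pairs of vertices
that share two points is $O(1)$. So is the expected number of triples whose three
pairs share three distinct points. Delete all these vertices, pairs and triples. With
probability at least $\frac12-o(1)$, at least half of the vertices remain.

In the remaining graph $G$, two adjacent vertices share exactly one point, and the
three edges of any triangle use the same point. So the vertices of a clique take
distinct values at one common point, and $G$ is $K_r$-free. It has maximum degree at
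most $\D$, and for some outcome
\[\frac{|V(G)|}{\alpha(G)}\ge\frac{\D n/2}{12kn}\ge\frac{\D\ln(r-1)}{72\ln\D}.\]
\proofend

\noindent{\bf Remark} By~\cite{dty}, forbidding any fixed three-colourable graph gives
$\chi\le(1+o(1))\D/\ln\D$. Theorem~\ref{mt2} shows that no single leading constant
works for all forbidden graphs.

\begin{thebibliography}{99}

\bibitem{aeks} M. Ajtai, P. Erd\H os, J. Koml\'os and E. Szemer\'edi.
On Tur\'an's theorem for sparse graphs. {\em Combinatorica} 1 (1981), 313--317.

\bibitem{aks} N. Alon, M. Krivelevich and B. Sudakov. Coloring graphs with sparse
neighborhoods. {\em J. Combin. Theory Ser. B} 77 (1999), 73--82.

\bibitem{bgg} N. Bansal, A. Gupta and G. Guruganesh. On the Lov\'asz theta function
for independent sets in sparse graphs. {\em Proceedings of STOC} (2015).

\bibitem{bknp} M. Bonamy, T. Kelly, P. Nelson and L. Postle. Bounding $\chi$ by a
fraction of $\D$ for graphs without large cliques. {\em J. Combin. Theory Ser. B} 157
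(2022), 263--282.

\bibitem{ed} E. Davies. Random independent sets and local sparsity.
arXiv:2609.04654 (2026).

\bibitem{ddmns} E. Davies, A. Dhawan, A. Methuku, H. Nguyen and J. Seo. Fractional
colorings of $K_r$-free graphs with local demands. arXiv:2611.04297 (2026).

\bibitem{dty} Z. Deng, Q. Tang and C. Yang. Colouring graphs with a forbidden
three-colourable subgraph. arXiv:2612.13245 (2026).

\bibitem{el} P. Erd\H os and L. Lov\'asz. Problems and results on 3-chromatic
hypergraphs and some related questions. In {\em Infinite and Finite Sets},
North-Holland (1975), 609--627.

\bibitem{aj} A. Johansson. Asymptotic choice number for triangle free graphs; and
The choice number of sparse graphs. Unpublished manuscripts (1996).

\bibitem{rk} Kang. Preprint (2026), as reported in~\cite{ddmns}.

\bibitem{ms} A. Martinsson and R. Steiner. Random independent sets in triangle-free
graphs. {\em Forum Math. Sigma} 13 (2025).

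\bibitem{mm} M. Molloy. The list chromatic number of graphs with small clique number.
{\em J. Combin. Theory Ser. B} 134 (2019), 264--284.

\bibitem{mos} T. Motzkin and E. Straus. Maxima for graphs and a new proof of a theorem
of Tur\'an. {\em Canad. J. Math.} 17 (1965), 533--540.

\bibitem{oa1} OpenAI. A logarithmic independence bound for clique-free graphs.
Preprint, github.com/openai/math (September 2026).

\bibitem{oa2} OpenAI. Correspondence coloring graphs with a forbidden clique.
Preprint, github.com/openai/math (October 2026).

\end{thebibliography}

\end{document}
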